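# The coarea formula for Lipschitz maps between Carnot manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karmanova and Vodopyanov obtained a coarea formula for smooth contact maps between Carnot manifolds. We prove the formula for every Lipschitz map from an arbitrary Borel subset of a Carnot manifold into another Carnot manifold, assuming only that the frames are of class $C^{1,\alpha}$. No condition is imposed on the differential, its kernel, or the characteristic set. The result is new for Carnot groups, where it shows that Magnani's coarea inequality is always an equality. It includes the maps $\mathbb H^n\to\mathbb R^k$, $n<k<2n$, left open by Antonelli and Young. We also prove that almost every fibre has a flat tangent measure at almost every point.

## 1. Introduction

### 1.1. Setting

As in [KV1], a *Carnot manifold* is a connected smooth Riemannian $n$-manifold $M$ with a filtration $H_1\subset\dots\subset H_s=TM$ of the following kind. Near each point there is a frame $X_1,\dots,X_n$ of class $C^{1,\alpha}$, $0<\alpha\le1$, with integer weights $1=w_1\le\dots\le w_n=s$, such that $H_j=\operatorname{span}\{X_i:w_i\le j\}$ and
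$$[X_i,X_j]=\sum_{w_k\le w_i+w_j}c_{ij}^kX_k,\qquad H_{j+1}=H_j+[H_1,H_j].$$
Carnot groups and smooth equiregular sub-Riemannian manifolds are examples. Let $d$ be the Carnot–Carathéodory distance and let $Q=\sum w_i$. Put
$$\delta_tz=(t^{w_i}z_i)_i,\qquad \|z\|=\max_i|z_i|^{1/w_i},\qquad \Phi_{x,t}(z)=\exp\Big(\sum_i t^{w_i}z_iX_i\Big)(x).$$

We use two facts from [KV1, §§2.1, 2.8]; for the second see also [BV, §1.6].

* **Tangent group.** The numbers $c_{ij}^k(x)$ with $w_k=w_i+w_j$ define a graded nilpotent Lie algebra $\mathfrak g_x=\mathbb R^n$. It is generated by its first layer $V_1=\mathbb R^{n_1}$.
* **Ball–box theorem.** The distance $d$ is finite, and $d(x,\Phi_{x,1}z)\asymp\|z\|$ for small $z$, locally uniformly in $x$.

We also regard $\mathfrak g_x$ as a group under the Baker–Campbell–Hausdorff (BCH) product. It carries the Carnot–Carathéodory distance $d_x$ defined by the inner product of $H_1(x)$.

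Let $N$ be a second Carnot manifold, of dimension $m$. Denote its frame by $Y_a$, its weights by $w'_a$, its charts by $\Psi_{y,t}$ and its tangent groups by $\mathfrak h_y$. Let $P=\sum w'_a$, and assume that
$$q:=Q-P\ge0 .$$

A *differential* (the $hc$-differential of [KV1]) of $f:E\subset M\to N$ at $x$ is a graded homomorphism $L=Df(x):\mathfrak g_x\to\mathfrak h_{f(x)}$ such that
$$d\big(f(\Phi_{x,1}z),\Psi_{f(x),1}(Lz)\big)=o(\|z\|)\qquad(z\to0,\ \Phi_{x,1}z\in E).$$
It is unique at density points of $E$. For Lipschitz maps it exists almost everywhere [Vo]; Corollary 4 below reproves this.

Throughout, $\mathcal H^a$ denotes either the Hausdorff measure or the spherical Hausdorff measure, with gauge $(\operatorname{diam})^a$. All statements hold for both choices. As in [M1], the *coarea factor* $\mathbf C(L)$ is $0$ if $L$ is not onto. If $L$ is onto, it is the constant for which
$$\int_{\mathfrak h_y}\mathcal H^q(S\cap L^{-1}(v))\,d\mathcal H^P(v)=\mathbf C(L)\,\mathcal H^Q(S)\qquad\text{for all Borel }S\subset\mathfrak g_x .$$
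It is computed in (6.1).

### 1.2. Results

**Theorem A.** *Let $E\subset M$ be a Borel set and let $f:E\to N$ be locally Lipschitz for the Carnot–Carathéodory distances. Then for every Borel function $h:E\to[0,\infty]$,*
$$\int_E h(x)\,\mathbf C(Df(x))\,d\mathcal H^Q(x)=\int_N\int_{f^{-1}(y)}h\,d\mathcal H^{Q-P}\,d\mathcal H^P(y).$$

We say that a measure $\mu$ has *blow-up* $\lambda$ at $x$ if
$$r^{-q}\int\psi\circ\Phi_{x,r}^{-1}\,d\mu\longrightarrow\int\psi\,d\lambda\quad\text{as }r\to0,\qquad\text{for all }\psi\in C_c(\mathbb R^n).$$

**Theorem B.** *Under the same assumptions, the following holds for $\mathcal H^P$-almost every $y$ and $\mathcal H^q$-almost every $x\in f^{-1}(y)$. The differential $Df(x)$ exists and is onto, and $\mathcal H^q\llcorner f^{-1}(y)$ has blow-up $\mathcal H^q\llcorner\ker Df(x)$ at $x$.*

If $M$ or $N$ is a Carnot group, both theorems also hold with any left-invariant homogeneous distance on that group.

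### 1.3. Previous results

*Carnot manifolds.* The paper [KV1] culminates in a coarea formula (§4) for contact maps of Riemannian class $C^{2,\varpi}$, $\varpi>0$, that satisfy a structural condition at characteristic points. In [KV2] the formula is proved for $C^{s+1}$ contact maps and $C^{s+1}$ frames on $M$. It is also proved there for $C^1$ contact maps and $C^2$ frames when the characteristic set is null. All these maps are locally Lipschitz.

*Carnot groups.* Magnani [M1] proved the inequality "$\ge$" of Theorem A for Lipschitz maps. For general Lipschitz maps with $Q>P$, equality was known in these cases:

* real-valued maps [M2];
* maps $\mathbb H^n\to\mathbb R^k$ with $k\le n$ [M3];
* maps $\mathbb H^n\to\mathbb R^{2n}$, by the 2026 theorem of Antonelli and Young [AY].

Equality was also known for $C^1_H$ maps under a splitting condition on the kernel of the differential [JNV]. The case of $C^{1,\alpha}_H$ maps with one-dimensional fibres in Heisenberg groups was treated in [Ko, MST]. The paper [AY] records that the Lipschitz case $\mathbb H^n\to\mathbb R^k$, $n<k<2n$, is open.

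Theorem A removes the smoothness and structural assumptions on the map in [KV1, KV2], and it covers every pair of Carnot groups with $Q\ge P$. The exceptional set of fibres in Theorem B cannot be omitted. Even for $C^1_H$ maps $\mathbb H^1\to\mathbb R^2$ with surjective differential, individual fibres can have zero or infinite $\mathcal H^2$-measure [Ko].

### 1.4. Method

We smooth $f$ at scale $t$ and follow the fibres of the smoothed map $F_t$ as $t\to0$. Stokes' theorem expresses the change of the fibre measure as the integral of a differential form. The key point (Lemma 6) is that this form is *quadratic* in the deviation $\beta$ of $f$ from a homomorphism. The linear term cancels because nilpotent Lie algebras are unimodular. Proposition 3 shows that $\beta$ is square integrable over locations and scales. It follows that the fibre measures converge for almost every $y$.

The idea of controlling almost every fibre by a Dorronsoro-type estimate is due to Antonelli and Young [AY]. For scalar estimates of this type see [Do, FO, Ry]; our proof of the scalar estimate uses a version of Wilson's intrinsic square function [Wi]. The smoothing adapts the centre-of-mass mollification of Kleiner, Müller and Xie [KMX]. The passage from blow-ups to Hausdorff measure follows Federer [Fe] and Magnani [M4].

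## 2. Charts

Both theorems are local. Near a point of $E$, the map $f$ extends to a Lipschitz map on the closure of $E$, and $h$ can be extended by zero. We therefore assume that:

* $E$ is compact and $f$ is Lipschitz;
* $E\subset\Omega$, where $\Omega$ is open and relatively compact in the domain of a frame;
* $f(E)$ lies in the domain of a frame and of a coordinate chart of $N$.

The passage to Borel subsets in Theorem B is explained at the end of its proof.

Let $\theta^i$ and $\eta^a$ be the coframes dual to $X_i$ and $Y_a$. Put
$$\mathrm{vol}=|\theta^1\wedge\dots\wedge\theta^n|,\qquad \nu=\eta^1\wedge\dots\wedge\eta^m,\qquad \mathrm{vol}_N=|\nu|,\qquad d\sigma=d\mathrm{vol}(x)\,\frac{dt}t .$$
Let $\hat X_i$ and $\hat Y_a$ be the left-invariant frames of the tangent groups. Write $z^{(1)}$ for the first-layer part of $z$, and put $B_R=(-R,R)^n$ and $\kappa=\alpha/s$. Metric balls $B(x,r)$ are open. The map $\Theta(x,x')=\Phi_{x,1}^{-1}(x')$ is $C^1$ near the diagonal, and $\Theta(x',x)=-\Theta(x,x')$.

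Constants may depend on the frames, on $\operatorname{Lip}f$, on fixed cutoff functions, and on the bounded sets in which chart variables range. They never depend on $x$ or $t$. We always take $t<t_0$, where $t_0$ is small in terms of the same data.

The next lemma is a form of the known nilpotent approximation estimates (compare [KV1, §2]). We prove the version we need. It applies equally to $N$.

**Lemma 1.** *Write $\Phi=\Phi_{x,t}$. The following hold uniformly for $x$ in a compact set and $z,z'\in B_R$.*

(a) *$\Phi^*(t^{w_i}X_i)=\hat X_i+O(t^\alpha)$. Hence $\Phi^*\mathrm{vol}=t^QJ\,dz$ with $J=1+O(t^\alpha)$.*

(b) *The map $T(z,z')=\delta_{1/t}\Theta(\Phi z,\Phi z')$ equals $z^{-1}z'+O(t^\alpha)$ in the $C^1$ norm.*

(c) *$C^{-1}|z-z'|\le t^{-1}d(\Phi z,\Phi z')\le C|z-z'|^{1/s}$, and $t^{-1}d(\Phi z,\Phi z')\to d_x(z,z')$ as $t\to0$.*

*Proof.* (a) Fix $\xi\in\mathbb R^n$. Let $b(\tau)$ be the vector of components of $\partial_\varepsilon|_{\varepsilon=0}\Phi(\tau(z+\varepsilon\xi))$ in the frame $t^{w_i}X_i$. The variational equation of the flow, which is valid for $C^1$ fields, reads
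$$\dot b_k=\xi_k-\sum_{i,j}t^{w_i+w_j-w_k}c^k_{ij}(\Phi(\tau z))\,z_ib_j,\qquad b(0)=0 .$$
Its coefficients differ by $O(t^\alpha)$ from those of the same equation in the group $\mathfrak g_x$. The solution of the latter at $\tau=1$ is the vector of components of $\xi$ in the frame $\hat X_i(z)$. This frame has a unipotent matrix. Gronwall's inequality gives (a).

(b) By the ball–box theorem, $\zeta=T(z,z')$ is bounded, and the curve $\tau\mapsto\Phi_{\Phi z,t}(\tau\zeta)$, $0\le\tau\le1$, stays in some $\Phi(B_{R'})$. By (a), in the chart $\Phi$ this curve goes from $z$ to $z'$ with velocity $\sum\zeta_i\hat X_i+O(t^\alpha)$. Thus $z'=z\zeta+O(t^\alpha)$.

Next, $T(z,\cdot)=\Phi_{\Phi z,t}^{-1}\circ\Phi$. Apply (a) at the two base points $x$ and $\Phi z$, whose structure constants differ by $O(t^\alpha)$. This gives
$$D_{z'}T\,\hat X_i(z')=\hat X_i(z^{-1}z')+O(t^\alpha).$$
Left translation by $z^{-1}$ satisfies the same identity without error, so the estimate for $D_{z'}T$ follows. The estimate for $D_zT$ follows because both $T(z,z')$ and $z^{-1}z'$ are antisymmetric.

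(c) Since $T(z,z)=0$, part (b) gives $|T(z,z')|\le C|z-z'|$. The ball–box theorem then gives the upper bound. By (a), a horizontal curve of unit speed has Euclidean speed at most $C/t$ in the chart. This gives the lower bound.

Finally, take a nearly shortest curve for one of the frames $\Phi^*(tX_i)$ and $\hat X_i$, $i\le n_1$, and use the same controls for the other frame. The endpoints differ by $O(t^\alpha)$, and the lengths differ by a factor $1+o(1)$. The upper bound just proved, and its analogue for $d_x$, give the convergence. ∎

In particular $\mathrm{vol}(B(x,r))\asymp r^Q$, so the Lebesgue differentiation theorem holds. Moreover, if $x$ is a density point of a set $S$, then
$$d(\Phi_{x,t}z,S)=o(t)\quad\text{locally uniformly in }z. \tag{2.1}$$

## 3. Square-integrable approximation by homomorphisms

Fix an even function $\varphi\in C_c^\infty(B_1)$ with $\varphi\ge0$ and $\int\varphi=1$. Take its support so small that $\Phi_{x,t}(\operatorname{supp}\varphi)\subset B(x,t/8)$.

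**Lemma 2.** *Let $u:M\to\mathbb R$ be Lipschitz and let $R\ge1$. There are a bounded Borel map $a:\Omega\times(0,t_0)\to\mathbb R^{n_1}$ and a nonnegative Borel function $e\in L^2(\Omega\times(0,t_0),\sigma)$ with the following properties. The limit $\lim_{t\to0}a(x,t)$ exists for almost every $x$. Whenever $x,x'\in\Omega$ and $x'=\Phi_{x,t}z$ with $z\in B_R$,*
$$|u(x')-u(x)-t\,a(x,t)\cdot z^{(1)}|\le t\,\big(e(x,t)+e(x',t)\big).$$

*Proof.* For $i\le n_1$, the difference quotients of $u$ along the flow of $X_i$ are bounded. So the distributional derivative $X_iu$ is bounded. Put
$$u_t(x)=\int(u\circ\Phi_{x,t})\,\varphi\,dz,\qquad a_i(x,t)=\int(X_iu\circ\Phi_{x,t})\,\varphi\,dz .$$
Then $a_i(x,t)\to X_iu(x)$ at Lebesgue points. Fix $R'$ large in terms of $R$, and set
$$W(x,t)=\sum_{i\le n_1}\sup_\psi\Big|\int(X_iu\circ\Phi_{x,t})\,\psi\,dz\Big|,$$
where the supremum is over $\psi\in C^1_c(B_{R'})$ with $\|\psi\|_{C^1}\le1$ and $\int\psi=0$.

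*Step 1: $W\in L^2(\sigma)$.* The supremum may be restricted to a countable family. It therefore suffices to bound the $L^2(\sigma)$ norm uniformly over all measurable choices $\psi=\psi_{x,t}$. Put
$$K_{x,t}=t^{-Q}(\psi_{x,t}-c\,\varphi)\circ\Phi_{x,t}^{-1},$$
where $c=c(x,t)=O(t^\alpha)$ is chosen so that $\int K_{x,t}\,d\mathrm{vol}=0$. The integral in the definition of $W$ equals $\langle X_iu,K_{x,t}\rangle+O(t^\alpha)$, with the inner product of $L^2(\mathrm{vol})$.

The function $K_{x,t}$ is supported in $B(x,Ct)$, is bounded by $Ct^{-Q}$, and is $Ct^{-Q-1}$-Lipschitz. Using the mean zero of $K_{x',t'}$, we get for $t'\le t$
$$|\langle K_{x,t},K_{x',t'}\rangle|\le C\,\frac{t'}t\,t^{-Q}\,\mathbf 1_{\{d(x,x')\le Ct\}} .$$
Hence $\int|\langle K_{x,t},K_{x',t'}\rangle|\,d\sigma(x',t')\le C$, where the range $t'>t$ is handled by symmetry. By Schur's test and the $TT^*$ argument, the operator $g\mapsto\langle g,K_{x,t}\rangle$ is bounded from $L^2(\mathrm{vol})$ to $L^2(\sigma)$. Apply this to $X_iu$ restricted to a compact neighbourhood of $\overline\Omega$.

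*Step 2.* Let $\phi\in C_c^\infty(B_{R'})$ have integral zero and bounded $C^s$ norm. We claim that
$$\frac1t\int(u\circ\Phi_{x,t})\,\phi\,dz=\sum_{i\le n_1}a_i(x,t)\int z_i\,\phi\,dz+O\big(W(x,t)+t^\alpha\big). \tag{3.1}$$

By integrating in one variable at a time, write $\phi$ as the divergence of a smooth field supported in the cube. Expand this field as $\sum h_k\hat X_k$. The $\hat X_k$ are divergence free, so $\phi=\sum\hat X_kh_k$. Each $\hat X_k$ is a linear combination of iterated commutators of first-layer fields, with coefficients bounded uniformly in $x$. Hence
$$\phi=\sum_{i\le n_1}\hat X_i\psi_i,\qquad \psi_i\in C_c^\infty(B_{R'}),\quad\|\psi_i\|_{C^1}\le C,\quad \int\psi_i=-\int z_i\phi .$$

In the left side of (3.1) we may replace $t^{-1}u\circ\Phi_{x,t}$ by the bounded function $t^{-1}(u\circ\Phi_{x,t}-u(x))$. Replacing $\hat X_i$ by $\Phi_{x,t}^*(tX_i)$ and $dz$ by $J\,dz$ then costs $O(t^\alpha)$. Now integrate by parts on $M$. Since $\operatorname{div}_{\mathrm{vol}}X_i$ is bounded, the result is
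$$-\sum_{i\le n_1}\int(X_iu\circ\Phi_{x,t})\,\psi_i\,dz+O(t^\alpha).$$
The function $\psi_i-(\int\psi_i)\varphi$ has mean zero, and (3.1) follows.

*Step 3.* Apply (3.1) to the even function $\phi=\varphi-2^Q\varphi\circ\delta_2$. This gives $|u_t-u_{t/2}|\le Ct(W+t^\alpha)$. Therefore
$$\frac{|u(x)-u_t(x)|}t\le C\sum_{l\ge0}2^{-l}W(x,2^{-l}t)+Ct^\alpha ,$$
and the right side is in $L^2(\sigma)$ by Minkowski's inequality.

If $x'=\Phi_{x,t}z$, Lemma 1(b),(c) gives
$$u_t(x')=\int u(\Phi_{x,t}z')\,\varphi(z^{-1}z')\,dz'+O(t^{1+\kappa}).$$
Apply (3.1) to $\phi=\varphi(z^{-1}\,\cdot)-\varphi$, whose first-layer moments are $z^{(1)}$. We obtain
$$|u_t(x')-u_t(x)-t\,a(x,t)\cdot z^{(1)}|\le Ct\,(W(x,t)+t^\kappa).$$
So we may take $e=C(|u-u_t|/t+W+t^\kappa)$. ∎

Let $\rho=d(\cdot,E)$. Define $\bar f:M\to N$ by composing $f$ with a Borel nearest-point map onto $E$. Then
$$d(\bar f(x),\bar f(x'))\le C\big(d(x,x')+\rho(x)\big). \tag{3.2}$$
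Let $D=\{(x,t):\rho(x)<t<t_0\}$. For $(x,t)\in D$ put
$$f_{x,t}=\Psi_{\bar f(x),t}^{-1}\circ\bar f\circ\Phi_{x,t}.$$
These maps are uniformly bounded on bounded sets. For a linear map $A:\mathfrak g_x\to\mathfrak h_{\bar f(x)}$, define its *defect* by
$$\operatorname{def}A=\sup_{|z|,|z'|\le1}\big|A[z,z']-[Az,Az']\big| .$$

**Proposition 3.** *There is a bounded Borel family of graded linear maps $A(x,t):\mathfrak g_x\to\mathfrak h_{\bar f(x)}$, $(x,t)\in D$, such that the bounded function*
$$\beta(x,t)=\|f_{x,t}-A(x,t)\|_{L^2(B_1)}+\operatorname{def}A(x,t)+t^\kappa$$
*belongs to $L^2(D,\sigma)$. Moreover, $\lim_{t\to0}A(x,t)$ exists for almost every $x\in E$.*

The error here is measured in the Euclidean norm of the rescaled chart, and $A$ need not be an exact homomorphism. These two choices keep all the estimates below linear.

*Proof. Step 1: the first layer.* Extend the coordinate functions of $f$ to Lipschitz functions on $M$, obtaining $u:M\to\mathbb R^m$. Then $|u-\bar f|\le C\rho$. In coordinates, for bounded $v$,
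$$\Psi_{y,t}(v)=y+t\sum_{w'_a=1}v_aY_a(y)+O(t^2).$$
Apply Lemma 2 to the components of $u$. Compose the resulting linear map $V_1\to\mathbb R^m$ with the covectors $\eta^a(\bar f(x))$, $w'_a=1$. This gives a bounded linear map $A_1(x,t)$ from $V_1$ to the first layer of $\mathfrak h_{\bar f(x)}$, and
$$|f_{x,t}(z)^{(1)}-A_1(x,t)z^{(1)}|\le C\big(e(x,t)+e(\Phi_{x,t}z,t)\big),\qquad z\in B_R. \tag{3.3}$$
Here $e$ is the sum of the functions given by Lemma 2, of $t^\kappa$, and of $(\rho/t)\mathbf 1_{\{\rho\le C_Rt\}}$, with $C_R$ large. It belongs to $L^2(\sigma)$, because $\int_{\rho/C_R}^\infty(\rho/t)^2\,dt/t\le C_R^2$. The value of $R$ is fixed in Step 3.

Let $\mathfrak f$ be the free nilpotent Lie algebra on $V_1$ whose step is the larger of the steps of $M$ and $N$. Give it a graded inner product. Let
$$p_x:\mathfrak f\to\mathfrak g_x,\qquad \tilde A(x,t):\mathfrak f\to\mathfrak h_{\bar f(x)}$$
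be the homomorphisms extending $\mathrm{id}_{V_1}$ and $A_1(x,t)$. The map $p_x$ is onto, and $p_x^+=p_x^T(p_xp_x^T)^{-1}$ is a graded right inverse, continuous in $x$. Define
$$A=\tilde A\,p_x^+ .$$
By Lemma 2, $A(x,t)$ converges as $t\to0$ for almost every $x\in E$.

*Step 2: broken horizontal lines.* For $\xi=(\xi_1,\dots,\xi_k)$ in a bounded subset of $V_1^k$, let $\Pi(\xi)=\xi_1\cdots\xi_k\in\mathfrak f$. Put $\xi(\tau)=\xi_l$ on $[l-1,l)$. Let $x_\tau$, $0\le\tau\le k$, be the path from $x$ with velocity $t\sum_i\xi(\tau)_iX_i$. We claim that
$$|f_{x,t}(p_x\Pi\xi)-\tilde A\,\Pi\xi|\le C\Big(e(x,t)+e(x_k,t)+\int_0^ke(x_\tau,t)\,d\tau\Big). \tag{3.4}$$

By Lemma 1(a), the curve $z(\tau)=\Phi_{x,t}^{-1}x_\tau$ satisfies
$$z(\tau)^{(1)}=\int_0^\tau\xi+O(t^\alpha),\qquad z(k)=p_x\Pi\xi+O(t^\alpha). \tag{3.5}$$

We first replace $\bar f(x_\tau)$ by a horizontal curve. The function $\varrho(\tau)=\rho(x_\tau)/t+t$ is $\Lambda$-Lipschitz for some constant $\Lambda\ge1$. Put $\tau_0=0$ and $\tau_{l+1}=\tau_l+\varrho(\tau_l)/(2\Lambda)$, as long as this is at most $k$. On $[\tau_l,\tau_{l+1}]$, and on the final leftover interval, we have $\varrho\ge\varrho(\tau_l)/2$. By (3.2), we also have $d(\bar f(x_\tau),\bar f(x_{\tau_l}))\le Ct\varrho(\tau_l)$ there.

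Join consecutive points $\bar f(x_{\tau_l})$ by nearly shortest horizontal curves of constant speed, and stay constant on the leftover interval. This gives a horizontal curve $c$ of speed at most $Ct$ with
$$c(0)=\bar f(x),\qquad d(c(\tau),\bar f(x_\tau))\le Ct\varrho(\tau)\le Ct\,e(x_\tau,t). \tag{3.6}$$

The curve $v=\Psi_{\bar f(x),t}^{-1}c$ satisfies $\dot v=\sum h_a\hat Y_a(v)+O(t^\alpha)$, with bounded first-layer controls $h$. Let $\hat v$ solve $\dot{\hat v}=\sum\hat h_a\hat Y_a(\hat v)$, $\hat v(0)=0$, with $\hat h=A_1\xi(\tau)$. Then $\hat v(k)=\tilde A\,\Pi\xi$.

Put $I(\tau)=\int_0^\tau(h-\hat h)$. By (3.5), $I=v^{(1)}-A_1z^{(1)}+O(t^\alpha)$. So (3.3), (3.6) and Lemma 1(c) give
$$|I(\tau)|\le C\big(e(x,t)+e(x_\tau,t)\big).$$
Integration by parts gives
$$v(\tau)-\hat v(\tau)=\sum_a\Big[\int_0^\tau\hat h_a\big(\hat Y_a(v)-\hat Y_a(\hat v)\big)+I_a(\tau)\hat Y_a(v(\tau))-\int_0^\tau I_a\,D\hat Y_a(v)\dot v\Big]+O(t^\alpha).$$
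Since $\dot v$ is bounded, Gronwall's inequality yields
$$|v(k)-\hat v(k)|\le C\Big(|I(k)|+\int_0^k|I|+t^\alpha\Big).$$
Finally, $|f_{x,t}(p_x\Pi\xi)-v(k)|\le Ce(x_k,t)$ by (3.2), (3.5), (3.6) and Lemma 1(c). This proves (3.4).

For fixed $t,\xi,\tau$, the map $x\mapsto x_\tau$ is a composition of flows and has Jacobian $1+O(t)$. Hence the right side of (3.4) is bounded in $L^2(D,\sigma)$, uniformly in $\xi$.

*Step 3: averaging over broken lines.* For large $k$, the polynomial map $\Pi$ is onto [FS, Lemma 1.40]. By Sard's theorem it is a submersion at some point. After doubling $k$ and appending the inverse word, it is a submersion at a point of $\Pi^{-1}(0)$. Also $\Pi(r\xi)=\delta_r\Pi(\xi)$. So for every bounded Borel set $\mathcal Y\subset\mathfrak f$ there is a bounded open set $\mathcal X\subset V_1^k$ such that
$$\int_{\mathcal Y}g\le C\int_{\mathcal X}g\circ\Pi\qquad\text{for all Borel }g\ge0 .$$

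Choose $\mathcal Y$ to contain all points $p_x^+z+Z$ with $x\in\Omega$, $z\in B_1$, and $Z$ in the unit ball $U_x$ of $\ker p_x$. Choose $R$ so that all the curves $z(\tau)$ with $\xi\in\mathcal X$ stay in $B_R$. By Step 2, the function
$$\Delta(x,t)^2=\int_{B_1}\int_{U_x}|f_{x,t}(z)-Az-\tilde AZ|^2\,dZ\,dz$$
is $\sigma$-integrable on $D$. (If $\ker p_x=0$, the inner integral is evaluation at $0$.) The cross term vanishes by the symmetry $Z\mapsto-Z$. Therefore
$$\|f_{x,t}-A\|_{L^2(B_1)}+\big\|\tilde A|_{\ker p_x}\big\|\le C\Delta .$$
Finally,
$$A[z,z']-[Az,Az']=\tilde A\big(p_x^+[z,z']-[p_x^+z,p_x^+z']\big),$$
and the argument of $\tilde A$ lies in $\ker p_x$. Thus $\operatorname{def}A\le C\Delta$. ∎

Call $x\in E$ *good* if it is a density point of $E$, the limit $L_x=\lim_{t\to0}A(x,t)$ exists, and $\int_0^{t_0}\beta(x,t)^2\,dt/t<\infty$. Almost every point of $E$ is good. After discarding a null set, we may assume that the good points form a Borel set.

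**Corollary 4.** *If $x$ is good, then $L_x$ is a graded homomorphism and $f_{x,t}\to L_x$ locally uniformly. In particular $Df(x)=L_x$.*

*Proof.* Fix $K\ge1$. For small $r$ there is $t\in[Kr,2Kr]$ with $\beta(x,t)=o(1)$ as $r\to0$. Hence $\operatorname{def}L_x=0$. Since $f_{x,r}=\delta_{t/r}\circ f_{x,t}\circ\delta_{r/t}$, we also get $f_{x,r}\to L_x$ in $L^2(B_K)$. By (2.1), (3.2) and Lemma 1(c),
$$|f_{x,r}(z)-f_{x,r}(z')|\le C|z-z'|^{1/s}+o(1)$$
on bounded sets. So the convergence is locally uniform. ∎

## 4. Smoothing and the quadratic cancellation

Put $\varphi_t(x,x')=t^{-Q}\varphi(\delta_{1/t}\Theta(x,x'))$. Let $\Theta_N$ and $T_N$ be the analogues of $\Theta$ and $T$ for $N$.

**Proposition 5.** *There is a $C^1$ map $F:D\to N$ with the following properties, where $F_t=F(\cdot,t)$.*

(i) *$d(F(x,t),\bar f(x))\le Ct$.*

(ii) *At every point of $D$,*
$$t^{w_i-w'_a}\eta^a(X_iF)=A^a_i+O(\beta),\qquad t^{1-w'_a}\eta^a(\partial_tF)=O(\beta).$$

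(iii) *If $x$ is good, then $\Psi_{f(x),t}^{-1}\circ F_t\circ\Phi_{x,t}\to L_x$ in $C^1_{\rm loc}(\mathbb R^n)$ as $t\to0$.*

*Proof.* We define $F(x,t)$ as the solution $y$ near $\bar f(x)$ of
$$\int\varphi_t(x,x')\,\Theta_N(y,\bar f(x'))\,d\mathrm{vol}(x')=0. \tag{4.1}$$
The left side is $C^1$ in $(x,t,y)$.

Fix $(x,t)\in D$, and write $\Phi=\Phi_{x,t}$ and $\Psi=\Psi_{\bar f(x),t}$. At the point $(\Phi\zeta,\tau t,\Psi v)$, equation (4.1) is equivalent to
$$g(\zeta,\tau,v):=\int\varphi\big(\delta_{1/\tau}T(\zeta,z)\big)\,T_N(v,f_{x,t}(z))\,J(z)\,dz=0 .$$
For a locally bounded Borel map $G:\mathbb R^n\to\mathbb R^m$ define
$$g_G(\zeta,\tau,v)=\int\varphi\big(\delta_{1/\tau}(\zeta^{-1}z)\big)\;v^{-1}G(z)\,dz ,$$
with products taken in the tangent groups. By Lemma 1, $g=g_{f_{x,t}}+O(t^\alpha)$ in $C^1$, for bounded $\zeta,v$ and $\tau\in[\frac12,2]$.

*Existence and regularity.* The $a$-th component of $g_G(\zeta,1,v)$ is $-v_a$ plus a polynomial in the coordinates of $v$ of smaller weight. So $g_G(\zeta,1,\cdot)$ is a polynomial diffeomorphism. Its coefficients and those of its inverse are bounded in terms of a local bound for $G$.

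Compose $g(0,1,\cdot)$ with the inverse of $g_{f_{x,t}}(0,1,\cdot)$. The result is $\mathrm{id}+O(t^\alpha)$ in $C^1$ on every fixed ball. By the contraction principle, there is a constant $R_0$ with the following property. For each fixed $R_1>R_0$ and small $t_0$, the map $g(0,1,\cdot)$ has exactly one zero $v_*$ with $|v_*|\le R_1$. This zero satisfies $|v_*|\le R_0$, and $\partial_vg$ has a uniformly bounded inverse there.

Set $F(x,t)=\Psi(v_*)$. Then (i) holds. The implicit function theorem gives a $C^1$ solution of (4.1) near $(x,t)$. By (3.2), its value at a nearby point $(x',t')$ is within $Ct'$ of $\bar f(x')$, with $C$ independent of $R_1$. If $R_1$ is large, uniqueness shows that this solution is $F$. Thus $F$ is $C^1$.

*Proof of (ii).* At points $(0,1,v)$ with $v$ bounded, the maps $g$ and $g_A$ differ by $O(\beta)$, and so do their first derivatives. Indeed, $f_{x,t}$ is not differentiated, and only its values on $\operatorname{supp}\varphi\subset B_1$ enter. A change of variables gives
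$$g_A(\zeta,\tau,v)=\tau^Q\int\varphi(z)\;v^{-1}\cdot A(\zeta\cdot\delta_\tau z)\,dz .$$
By the BCH formula, $A(\zeta\cdot z)-A\zeta\cdot Az$ is a polynomial with coefficients $O(\operatorname{def}A)$. So, up to $O(\beta)$ in $C^1$, the map $g_A$ equals
$$g^\flat(\zeta,\tau,v)=\tau^Q\int\varphi(z)\;v^{-1}\cdot A\zeta\cdot A\delta_\tau z\,dz .$$
Since $\varphi$ is even, $g^\flat(\zeta,\tau,A\zeta)=0$ identically.

The map $g^\flat(0,1,\cdot)=g_A(0,1,\cdot)$ vanishes at $0$ and is $O(\beta)$ at $v_*$. Its inverse is uniformly Lipschitz on bounded sets. Hence $v_*=O(\beta)$, and
$$Dg(0,1,v_*)=Dg^\flat(0,1,0)+O(\beta).$$
Let $v(\zeta,\tau)=\Psi^{-1}F(\Phi\zeta,\tau t)$. Differentiate the identities $g(\zeta,\tau,v(\zeta,\tau))=0$ and $g^\flat(\zeta,\tau,A\zeta)=0$ at $(0,1)$, and subtract. This gives
$$\partial_\zeta v=A+O(\beta),\qquad\partial_\tau v=O(\beta).$$
Now $D\Phi(0)$ sends the standard basis to the vectors $t^{w_i}X_i(x)$. At $v_*$ we have $t^{-w'_a}\Psi^*\eta^a=dv_a+O(|v_*|+t^\alpha)$. This proves (ii).

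*Proof of (iii).* Let $\zeta$ range over a compact set. By (2.1), $(\Phi\zeta,t)\in D$ for small $t$, and by (i), $v(\zeta,1)$ is bounded. By Corollary 4, $g(\cdot,1,\cdot)\to g_{L_x}(\cdot,1,\cdot)$ in $C^1_{\rm loc}$. The limit vanishes exactly when $v=L_x\zeta$, and its $v$-derivative is invertible. So $v(\zeta,1)\to L_x\zeta$ uniformly. The derivatives converge by implicit differentiation. ∎

Call a form on $\Omega$ *admissible* if it is
$$\omega=\pm\,\theta^{i_1}\wedge\dots\wedge\theta^{i_{n-m}}\qquad\text{with }w_{i_1}+\dots+w_{i_{n-m}}=q .$$
If $n=m$ and $q=0$, this means $\omega=\pm1$. For a $C^1$ function $g(x,t)$ put
$$|dg|_t=t|\partial_tg|+\sum_it^{w_i}|X_ig| .$$
We compare forms of top degree on $D$ pointwise with the density $\sigma$.

**Lemma 6.** *If $\omega$ is admissible, then everywhere on $D$*
$$|F^*\nu\wedge d\omega|\le C(\beta^2+t)\,\sigma,\qquad |F^*\nu\wedge dg\wedge\omega|\le C\,|dg|_t\,\sigma .$$

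*Proof.* Fix $(x,t)$ and use the covectors $\bar\theta^0=dt/t$ and $\bar\theta^i=t^{-w_i}\theta^i$. Then $\sigma=t^Q|\bar\theta^0\wedge\dots\wedge\bar\theta^n|$. Also $\omega=t^q\bar\omega$, where $\bar\omega$ is the same monomial in the $\bar\theta^i$. By Proposition 5(ii),
$$F^*\eta^a=t^{w'_a}\Big(V^a\bar\theta^0+\sum_i\bar A^a_i\bar\theta^i\Big),\qquad V=O(\beta),\quad\bar A=A+O(\beta).$$
These coefficients are bounded and $P+q=Q$. This gives the second estimate.

For the first, identify $\bar\theta^1,\dots,\bar\theta^n$ with the standard basis of $\mathfrak g_x^*$. Let $\partial$ and $\partial'$ be the exterior differentials on left-invariant forms of $\mathfrak g_x$ and $\mathfrak h_{\bar f(x)}$. The structure equations $d\theta^k=-\sum_{i<j}c^k_{ij}\theta^i\wedge\theta^j$ give
$$d\omega=t^q\big(\partial\bar\omega+O(t)\big),$$
and this form does not contain $dt$. Let $\nu_0=dv_1\wedge\dots\wedge dv_m$ and $\vartheta=\iota_V\nu_0$, so that $\vartheta=O(\beta)$. Only the part of $F^*\nu$ containing $dt$ contributes to $F^*\nu\wedge d\omega$. Hence
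$$F^*\nu\wedge d\omega=t^Q\,\bar\theta^0\wedge\bar A^*\vartheta\wedge\big(\partial\bar\omega+O(t)\big)=t^Q\,\bar\theta^0\wedge\big(A^*\vartheta\wedge\partial\bar\omega+O(\beta^2+t)\big).$$

A nilpotent Lie algebra is unimodular, so all its forms of degree one less than the dimension are closed. We use this in both algebras:
$$\partial'\vartheta=0,\qquad\partial(A^*\vartheta\wedge\bar\omega)=0 .$$
Therefore
$$A^*\vartheta\wedge\partial\bar\omega=\pm\big((\partial A^*-A^*\partial')\vartheta\big)\wedge\bar\omega .$$
The operator $\partial A^*-A^*\partial'$ is $O(\operatorname{def}A)$ on $1$-forms, by the definition of the defect. By the Leibniz rule it is $O(\operatorname{def}A)$ on all forms. So the last expression is $O(\beta^2)$. ∎

## 5. Measures on the fibres

Write $E_y=\{x\in E:f(x)=y\}$. We first remove the negligible sets by the standard covering argument (compare [M1]).

**Lemma 7.** *Suppose that $S\subset E$ is $\mathrm{vol}$-null, or that $S$ consists of good points at which $L_x$ is not onto. Then $\mathcal H^q(S\cap E_y)=0$ for $\mathrm{vol}_N$-almost every $y$.*

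*Proof.* Let $Y(x,r)=f(E\cap\overline B(x,5r))$. We always have $\mathrm{vol}_N(Y(x,r))\le Cr^P$. In the second case, Corollary 4 gives $\mathrm{vol}_N(Y(x,r))=o(r^P)$ for each $x\in S$. Indeed, the rescaled image lies in an $o(1)$-neighbourhood of a bounded part of a proper subspace.

Given $\varepsilon>0$, the $5r$-covering lemma gives disjoint balls $B(x_l,r_l)$ with $x_l\in S$ and $r_l<\varepsilon$, whose fivefold enlargements cover $S$. In the first case we take them inside an open set of volume less than $\varepsilon$. In the second case we require $\mathrm{vol}_N(Y(x_l,r_l))\le\varepsilon r_l^P$. In both cases the function
$$g_\varepsilon=\sum_l(10r_l)^q\,\mathbf 1_{Y(x_l,r_l)}$$
has integral at most $C\varepsilon$. Since $\mathcal H^q(S\cap E_y)\le\liminf_{i}g_{1/i}(y)$, Fatou's lemma finishes the proof. ∎

For a linear surjection $L:\mathbb R^n\to\mathbb R^m$, let $\lambda_L$ be $(\det LL^T)^{-1/2}$ times Euclidean volume on $\ker L$. If $L$ is a graded homomorphism, this is a Haar measure on $\ker L$, homogeneous of degree $q$.

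For an admissible $\omega$, define a bounded continuous function $j_t(x)$ on $D$ by
$$F_t^*\nu\wedge\omega=j_t\,\theta^1\wedge\dots\wedge\theta^n .$$
Let $\hat\omega$ be the left-invariant form on $\mathfrak g_x$ corresponding to $\omega$. At a good point $x$, the form $L_x^*\nu_0\wedge\hat\omega$ is left-invariant, so it equals $j(x)\,dz$ for a number $j(x)$. By Proposition 5(iii) and Lemma 1(a),
$$j_t(\Phi_{x,t}z)\to j(x)\quad\text{locally uniformly in }z. \tag{5.1}$$
If $j(x)>0$, then $L_x$ is onto. In that case $|\hat\omega|$ restricted to $\ker L_x$ equals $j(x)\lambda_{L_x}$, since both are Haar measures with the same density at $0$.

For an admissible $\omega$ and an integer $k>1/t_0$, define the *piece*
$$E'=\{x\in E:\ j_t(x')\ge1/k\ \text{ whenever }\ d(x,x')<t<1/k\}.$$
It is compact, and there are countably many pieces. At every good point of $E'$ we have $j\ge1/k$.

Every good point $x$ at which $L_x$ is onto lies in some piece. To see this, choose a nonzero $m\times m$ minor of $L_x$. Because $L_x$ is graded, the weights of its columns sum to $P$. The remaining indices, with a suitable sign, give an admissible $\omega$ with $j(x)>0$. Now apply (5.1).

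**Proposition 8.** *Let $E'$ be a piece. For $\mathrm{vol}_N$-almost every $y$ there are a finite Borel measure $\mu_y$ on $E'\cap E_y$ and a Borel set $S_y\subset E'\cap E_y$ of good points such that:*

(a) *$\int_N\mu_y(h)\,d\mathrm{vol}_N(y)=\int_{E'}h\,j\,d\mathrm{vol}$ for all Borel $h\ge0$;*

(b) *$(E'\cap E_y)\setminus S_y$ is null for both $\mu_y$ and $\mathcal H^q$;*

(c) *$\mu_y$ has blow-up $j(x)\lambda_{L_x}$ at every $x\in S_y$.*

*Proof.* Constants may now depend on $k$. Let $\rho'=d(\cdot,E')$ and
$$D'=\{(x,t):\rho'(x)<t<1/k\}\subset D .$$
On $D'$ we have $j_t\ge1/k$, so each $F_t$ is a submersion there.

*Step 1: approximating measures.* Take a smooth function $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
$$\chi(x,t)=\frac{\int\varphi_t(x,x')\,\chi_0(\rho'(x')/t)\,d\mathrm{vol}(x')}{\int\varphi_t(x,x')\,d\mathrm{vol}(x')} .$$
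This $C^1$ function equals $1$ where $\rho'\le t/8$ and vanishes where $\rho'\ge5t/8$. Lemma 1(b) gives $|d\chi|_t\le C$, and hence $|d\chi|_t\le C\rho'/t$.

The set $\Sigma_y=D'\cap F^{-1}(y)$ is a $C^1$ manifold, and so are its time slices $\Sigma_{t,y}$. The form $\omega$ restricts to a volume form on $\Sigma_{t,y}$. Let $\ell_{t,y}$ be the corresponding positive measure. Fubini's theorem for submersions gives
$$\int_N\ell_{t,y}(h)\,d\mathrm{vol}_N(y)=\int_{\{\rho'<t\}}h\,j_t\,d\mathrm{vol}. \tag{5.2}$$
Define
$$\mu_{t,y}=\chi(\cdot,t)\,\ell_{t,y},\qquad d\Xi_y(x,t)=\Big(\beta^2+t+\frac{\rho'}t\Big)\,d\ell_{t,y}(x)\,\frac{dt}t .$$
By (5.2) and Proposition 3,
$$\int_N\Xi_y(D')\,d\mathrm{vol}_N(y)\le C\int_{D'}\Big(\beta^2+t+\frac{\rho'}t\Big)\,d\sigma<\infty . \tag{5.3}$$

*Step 2: Stokes' theorem.* Orient $\Sigma_y$ by $dt\wedge\omega$. Any $(n-m+1)$-form $\Upsilon$ restricts on $\Sigma_y$ to $c\,\frac{dt}t\wedge\omega$, where the function $c$ is determined by
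$$F^*\nu\wedge\Upsilon=c\;F^*\nu\wedge\tfrac{dt}t\wedge\omega .$$
Here $|F^*\nu\wedge\frac{dt}t\wedge\omega|=j_t\sigma\ge\sigma/k$. For $\psi\in C^1(\Omega)$, apply this to
$$\Upsilon=d(\chi\psi\omega)=\chi\psi\,d\omega+\psi\,d\chi\wedge\omega+\chi\,d\psi\wedge\omega .$$
Between any two times $0<t<t'<1/k$, the support of $\chi$ is a compact subset of $D'$. So Stokes' theorem on $\Sigma_y$ and Lemma 6 give, for every $y$,
$$|\mu_{t',y}(\psi)-\mu_{t,y}(\psi)|\le C\int_{\Omega\times(t,t')}|\psi|\,d\Xi_y+C\int_t^{t'}\mu_{\tau,y}\big(|d\psi|_\tau\big)\,\frac{d\tau}\tau . \tag{5.4}$$

*Step 3: convergence.* Let $t_1=1/(2k)$. Taking $\psi=1$ in (5.4) gives
$$\sup_{t\le t_1}\mu_{t,y}(\Omega)\le\mu_{t_1,y}(\Omega)+C\,\Xi_y(D')=:\mathcal M(y).$$
By (5.2) and (5.3), $\mathcal M$ is integrable.

Suppose that $\mathcal M(y)<\infty$. On the common compact support of the measures we have $|d\psi|_\tau\le C_\psi\tau$. So (5.4) shows that $\mu_{t,y}(\psi)$ converges as $t\to0$. Hence $\mu_{t,y}$ converges weakly to a finite positive measure $\mu_y$. By Proposition 5(i) and (3.2), $\mu_y$ is supported in $E'\cap E_y$.

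We have $\chi(\cdot,t)\to\mathbf 1_{E'}$ pointwise, and $j_t\to j$ almost everywhere on $E'$. Dominated convergence in (5.2) gives (a) for continuous $h$. The monotone class theorem gives (a), including measurability in $y$, for Borel $h$.

*Step 4: the set $S_y$.* Let $E''$ be the set of good points of $E'$ that are density points of $E'$. By (a) and Lemma 7, for almost every $y$ the set $(E'\setminus E'')\cap E_y$ is null for both $\mu_y$ and $\mathcal H^q$. Fix such a $y$ with $\mathcal M(y)<\infty$. We claim that
$$\Xi_y\big(B(x,r)\times(0,r)\big)=o\big(r^q+\mu_y(B(x,5r))\big)\qquad(r\to0) \tag{5.5}$$
for all $x\in E'$ outside a set that is null for both measures.

Consider the set where the upper limit of the ratio of the two quantities in (5.5) exceeds $\delta>0$. For any $r_0>0$, this set is covered by balls $B(x_l,5r_l)$ such that $r_l<r_0$, the balls $B(x_l,r_l)$ are disjoint, and the ratio at $(x_l,r_l)$ exceeds $\delta$. Then
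$$\sum_l\big(r_l^q+\mu_y(B(x_l,5r_l))\big)\le\delta^{-1}\,\Xi_y\big(\Omega\times(0,r_0)\big).$$
The right side tends to $0$ with $r_0$, because $\Xi_y$ is finite. This proves the claim.

Choose a Borel set $S_y\subset E''\cap E_y$ that satisfies (b) and on which (5.5) holds.

*Step 5: the blow-up.* Fix $x\in S_y$, and put $\lambda=j(x)\lambda_{L_x}$. For $\psi\in C_c^1(\mathbb R^n)$ write $\psi_r=\psi\circ\Phi_{x,r}^{-1}$. For each fixed $\varepsilon\in(0,1]$ we have
$$r^{-q}\mu_{\varepsilon r,y}(\psi_r)\to\lambda(\psi)\qquad(r\to0). \tag{5.6}$$

Indeed, conjugating Proposition 5(iii) by $\delta_\varepsilon$ shows that $\Psi_{y,r}^{-1}\circ F_{\varepsilon r}\circ\Phi_{x,r}\to L_x$ in $C^1_{\rm loc}$. The zero sets of these maps are the rescaled slices $\Sigma_{\varepsilon r,y}$. They therefore converge to $\ker L_x$, locally as $C^1$ graphs. Moreover $r^{-q}\Phi_{x,r}^*\omega\to\hat\omega$ locally uniformly. Finally, by (2.1), $\chi(\cdot,\varepsilon r)=1$ on $\operatorname{supp}\psi_r$ for small $r$. This proves (5.6).

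There is $b=b(\psi)\ge1$ such that $\psi_r$ is supported in $B(x,br)$. Also $|d\psi_r|_\tau\le C_\psi\tau/r$ for $\tau\le r$. So for $0<t\le\varepsilon r$, inequality (5.4) gives
$$|\mu_{t,y}(\psi_r)-\mu_{\varepsilon r,y}(\psi_r)|\le C_\psi\,\Xi_y\big(B(x,br)\times(0,br)\big)+C_\psi\,\varepsilon\sup_{\tau\le\varepsilon r}\mu_{\tau,y}(B(x,br)), \tag{5.7}$$
with $C_\psi\ge1$ independent of $\varepsilon$.

We first use (5.7) to bound the mass of small balls. Fix $\psi\ge0$ such that $\psi_r\ge1$ on $B(x,r)$ for small $r$. Put
$$\varepsilon_0=\frac1{4C_\psi(5b)^q},\qquad\Gamma(r)=\sup_{t\le\varepsilon_0r}\mu_{t,y}(B(x,r)).$$
For small $r$, the function $\Gamma$ is nondecreasing and bounded by $\mathcal M(y)$. By lower semicontinuity, $\mu_y(B(x,r))\le\Gamma(r)$. So (5.5)–(5.7), with $\varepsilon=\varepsilon_0$, give
$$\Gamma(r)\le C_1r^q+\big(C_\psi\varepsilon_0+o(1)\big)\,\Gamma(5br).$$
Thus, for all $r$ below some $r_0$,
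$$\frac{\Gamma(r)}{r^q}\le C_1+\frac12\,\frac{\Gamma(5br)}{(5br)^q}.$$
The ratio $\Gamma(r)/r^q$ is bounded on $[r_0,5br_0]$. Iterating, we obtain $\Gamma(r)\le C_xr^q$ for all small $r$. In particular, the left side of (5.5) is $o(r^q)$.

Now let $\psi\in C_c^1(\mathbb R^n)$ be arbitrary and let $\varepsilon\le\varepsilon_0$. Let $t\to0$ in (5.7), divide by $r^q$, and use (5.6). We get
$$\limsup_{r\to0}\big|r^{-q}\mu_y(\psi_r)-\lambda(\psi)\big|\le C_{x,\psi}\,\varepsilon .$$
Let $\varepsilon\to0$. Since the measures are positive, the convergence extends to all $\psi\in C_c(\mathbb R^n)$. This proves (c). ∎

## 6. Proofs of the theorems

Let $\mathcal F$ be the family of compact sets if $\mathcal H$ is the Hausdorff measure, and the family of closed balls if it is the spherical measure. In both cases we keep only sets of positive diameter.

Let $\lambda$ be a Haar measure on a graded subgroup $K\subset\mathfrak g_x$ of homogeneous dimension $q$. Put
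$$\mathfrak m(\lambda)=\sup_{U\in\mathcal F}\frac{\lambda(U)}{(\operatorname{diam}_{d_x}U)^q}.$$
By left invariance and homogeneity, $0<\mathfrak m(\lambda)<\infty$. The supremum may be taken over finite unions of rational cubes, or over balls with rational centres and radii, respectively. So $\mathfrak m(\lambda_x)$ is Borel in $x$ whenever $\lambda_x$ is.

**Lemma 9.** *Let $\mu$ be a finite Borel measure on $\Omega$ and let $S$ be a Borel set. Suppose that at each $x\in S$ the measure $\mu$ has as blow-up a Haar measure $\lambda_x$ as above, depending in a Borel way on $x$. Then*
$$\mu\llcorner S=\mathfrak m(\lambda_x)\,\mathcal H^q\llcorner S .$$

*Proof.* If $q=0$, the hypothesis gives $\mu(\{x\})=\mathfrak m(\lambda_x)>0$ on $S$, and the claim follows.

Let $q>0$. Let $\mathfrak d(x)$ be the upper limit of $\mu(U)/(\operatorname{diam}U)^q$ over sets $U\in\mathcal F$ that contain $x$, as $\operatorname{diam}U\to0$. Federer's density theorems [Fe, 2.10.17–18] (see also [M4]) give the following for Borel sets $S'$ and $\tau>0$:

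* if $\mathfrak d<\tau$ on $S'$, then $\mu(S')\le\tau\mathcal H^q(S')$;
* if $\mathfrak d>\tau$ on $S'$, then $\mu(S')\ge\tau\mathcal H^q(S')$.

By splitting $S$ into sets on which $\mathfrak m(\lambda_x)$ is nearly constant, it suffices to show that $\mathfrak d(x)=\mathfrak m(\lambda_x)$ on $S$.

Let $U_l\ni x$ be sets in $\mathcal F$ with diameters $r_l\to0$. A subsequence of $\Phi_{x,r_l}^{-1}U_l$ converges in the Hausdorff metric to a compact set $U$. By Lemma 1(c), $U$ has $d_x$-diameter $1$, and it is a ball if the $U_l$ are balls. Along this subsequence, $\limsup r_l^{-q}\mu(U_l)\le\lambda_x(U)$. Thus $\mathfrak d(x)\le\mathfrak m(\lambda_x)$.

Conversely, let $U\in\mathcal F$ satisfy $\lambda_x(U)>0$. After a left translation by an element of $\operatorname{supp}\lambda_x$, we may assume that $0\in U$. Enlarge $U$ by $\varepsilon$ and transport it to $M$ by $\Phi_{x,r}$. In the spherical case, use instead the ball of $M$ with the corresponding centre and radius. Letting $r\to0$ and then $\varepsilon\to0$ gives $\mathfrak d(x)\ge\lambda_x(U)/(\operatorname{diam}U)^q$. ∎

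The lemma holds with any exponent in place of $q$. Applied to a Haar measure in the tangent group itself, it gives $\lambda=\mathfrak m(\lambda)\,\mathcal H^q\llcorner K$. Applied to the volumes, using Lemma 1(a), it gives
$$\mathrm{vol}=a_M\,\mathcal H^Q,\qquad\mathrm{vol}_N=a_N\,\mathcal H^P .$$
Here $a_M(x)$ and $a_N(y)$ are the values of $\mathfrak m$ at Lebesgue measure on $\mathfrak g_x$ and on $\mathfrak h_y$.

Let $L:\mathfrak g_x\to\mathfrak h_y$ be a surjective graded homomorphism. Lebesgue measure on $\mathfrak g_x$ is the integral, with respect to $dv$, of the left translates of $\lambda_L$ to the fibres $L^{-1}(v)$. Hence
$$\mathbf C(L)=\frac{a_M(x)}{a_N(y)\,\mathfrak m(\lambda_L)} . \tag{6.1}$$
This is $\sqrt{\det LL^T}$ times a locally bounded factor that depends only on the two tangent groups and on $\ker L$.

**Proof of Theorem A.** Let $E'$ be a piece. By Proposition 8(b),(c) and Lemma 9, for almost every $y$,
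$$\mu_y=j(x)\,\mathfrak m(\lambda_{L_x})\;\mathcal H^q\llcorner(E'\cap E_y). \tag{6.2}$$
Proposition 8(a) then gives
$$\int_N\int_{E'\cap E_y}h\,d\mathcal H^q\,d\mathrm{vol}_N(y)=\int_{E'}\frac{h(x)}{\mathfrak m(\lambda_{L_x})}\,d\mathrm{vol}(x). \tag{6.3}$$
Replace $h$ by $h/(a_N\circ f)$ and use (6.1). This proves the theorem, including measurability of the inner integral, when $h$ vanishes outside one piece. By countable additivity it holds when $h$ vanishes outside the union of the pieces.

The rest of $E$ consists of a null set and of good points at which $L_x$ is not onto. It contributes nothing to the left side of the formula. By Lemma 7, it contributes nothing to the right side. ∎

**Proof of Theorem B.** By Theorem A and (6.1), the measure $\pi_y=\mathcal H^q\llcorner E_y$ is finite for almost every $y$. By Lemma 7 and Proposition 8(b), for almost every $y$ it is concentrated on the union of the sets $S_y$ belonging to the countably many pieces. On one such set, (6.2) gives $\pi_y=g\,\mu_y$ with $g(x)=1/(j(x)\mathfrak m(\lambda_{L_x}))$.

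We use a standard consequence of the $5r$-covering lemma [Fe, 2.10.19]. If a finite Borel measure gives no mass to a Borel set $S$, then its mass on $B(x,r)$ is $o(r^q)$ for $\mathcal H^q$-almost every $x\in S$.

Apply this to the sets $S=S_y\cap\{c_1<g<c_2\}$ with $c_1,c_2$ rational, and to the restrictions of $\pi_y$ and $\mu_y$ to the complement of $S$. It follows that at almost every $x\in S_y$ the blow-up of $\pi_y$ is $g(x)$ times that of $\mu_y$. It therefore equals
$$\lambda_{L_x}/\mathfrak m(\lambda_{L_x})=\mathcal H^q\llcorner\ker L_x .$$

The same covering fact shows that restricting $\pi_y$ to a Borel set does not change the blow-up at almost every point of that set. This removes the assumption that $E$ is compact. ∎

**Other distances.** The exact choice of distance matters only in Lemma 9, through the convergence in Lemma 1(c). On a Carnot group, every left-invariant homogeneous distance is bi-Lipschitz equivalent to $d$, and for it that convergence is an identity. So both theorems hold for these distances.

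**The normalisation of [KV1].** Let $\mathbf B$ be the product of the Euclidean unit balls of the layers. Let $b_l$ be the volume of the unit ball in $\mathbb R^l$, and let $n_l,m_l$ be the dimensions of the layers of $M$ and $N$. In [KV1] the fibre measure is normalised so that $\Phi_{x,r}(\mathbf B)$ has mass asymptotic to $b_qr^q$. By the proof of Theorem B, the measure
$$\tilde\pi_y=\frac{b_q}{\mathcal H^q(\mathbf B\cap\ker Df(x))}\;\mathcal H^q\llcorner E_y$$
has this property almost everywhere, for almost every $y$. Since $\lambda_L(\mathbf B)=(\det LL^T)^{-1/2}\prod_lb_{n_l-m_l}$, formula (6.3) becomes
$$\int_N\tilde\pi_y(h)\,d\mathrm{vol}_N(y)=\frac{b_q}{\prod_lb_{n_l-m_l}}\int_Eh\,\sqrt{\det\big(Df\,Df^T\big)}\;d\mathrm{vol}.$$
Here we assume $n_l\ge m_l$ for all $l$; otherwise no differential is onto. Up to the constants that convert the two volumes into Hausdorff measures, this is the explicit formula of [KV1, §4], now for all Lipschitz maps.
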